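# The lower bound theorem for cubical polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Jockusch's 1993 lower bound conjecture for cubical polytopes and determine the cases of equality. The edge bound holds for all cubical pseudomanifolds. We also prove every inequality of the cubical generalized lower bound conjecture for spheres that immerse in a cube, with a refinement by Betti numbers for manifolds. For these inequalities we adapt the filtration by which Renaudineau and Shaw bound the Betti numbers of real hypersurfaces by Hodge numbers.

## 1. Introduction

In this paper a *cubical complex* is a finite regular CW complex $K$ such that:

- every closed cell, with its faces, is a combinatorial cube;
- the graph of $K$ has no multiple edges;
- a face containing a vertex $v$ is determined by its edges at $v$.

This includes cubical complexes in the usual sense, where two faces meet in a face, and in particular boundaries of cubical polytopes. The link $\Delta_v$ is a simplicial complex whose vertices are the edges at $v$.

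Throughout, $K$ is pure of dimension $n=d-1$, has vertex set $V$, and has $f_j$ faces of dimension $j$. Faces of dimension $n$ and $n-1$ are *facets* and *ridges*. We call $K$ a *pseudomanifold* if each ridge lies in exactly two facets and any two facets are joined by a chain of facets sharing ridges.

Adin [1] defined the cubical $h$- and $g$-vectors by
$$h^c_0=2^n,\qquad h^c_q+h^c_{q+1}=\sum_{v\in V}h_q(\Delta_v),\qquad g^c_q=h^c_q-h^c_{q-1}.$$
Write $g_q=h_q-h_{q-1}$ for simplicial complexes, with $g_0=1$. Then
$$h^c_{k+1}=\sum_{q=0}^k(-1)^{k-q}\sum_v h_q(\Delta_v)-(-1)^k2^n,\tag{1}$$
$$g^c_{k+1}=\sum_{q=0}^k(-1)^{k-q}\sum_v g_q(\Delta_v)-(-1)^k2^d.\tag{2}$$
In particular $g_1^c=f_0-2^d$ and $g_2^c=2f_1-(d+1)f_0+2^d$.

A *capped sphere* is obtained from the boundary of the $d$-cube by repeatedly replacing a facet with the other $2d-1$ facets of a new $d$-cube. These are the cubical analogues of stacked spheres.

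### The problems and previous results

1. **The cubical lower bound conjecture** (Jockusch [9]). The face numbers of capped polytopes, as affine functions of $f_0$, are lower bounds for all cubical $d$-polytopes. Equivalently, $g_2^c\ge0$.
2. **The cubical generalized lower bound conjecture** (Adin [1], Babson–Billera–Chan [4]). Cubical $d$-polytopes satisfy $g_i^c\geq0$ for $1\le i\le d/2$, and the closed cone spanned by their vectors $(g^c_1,\dots,g^c_{\lfloor d/2\rfloor})$ is the nonnegative orthant.
3. **Adin's question** [1]. Is $h^c\ge0$ for Cohen–Macaulay cubical complexes?

Blind and Blind [6] proved $g_1^c\ge0$, and Klee [12] extended this to pseudomanifolds. Klee also proved $g_k^c\ge0$ for polytopes of dimension $d=2k+1$, which gives Jockusch's conjecture for $d=5$. For odd $d$ he obtained all the inequalities when every vertex figure has $g_2\le2$.

Kalai, Nevo and Novik [10] proposed an approach to Jockusch's conjecture through bipartite rigidity. Adin, Kalmanovich and Nevo [2] proved that the cone in Problem 2 contains the orthant, and they record Problem 2 as known for $d\le5$. To my knowledge, Problem 1 was open for every $d\ge6$. Problem 3 has a positive answer for shellable complexes [1] and for the entry $h^c_{d-1}$ [3].

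### New results

**Theorem A.** *Let $K$ be a cubical pseudomanifold of dimension $d-1\ge2$. Then*
$$f_1\ \ge\ \frac{d+1}{2}f_0-2^{d-1}.$$
*For $d\ge4$, equality holds if and only if $K$ is a capped sphere.*

**Corollary A′ (Jockusch's conjecture).** *Let $P$ be a cubical $d$-polytope with $d\ge4$, and put $t=f_0/2^{d-1}-2$. Then*
$$f_j\ge 2^{d-j}\binom dj+t\left(2^{d-j}\binom dj-2^{d-1-j}\binom{d-1}j\right)\qquad(1\le j\le d-2),$$
*and $f_{d-1}\ge 2d+t(2d-2)$. Any one of these is an equality if and only if $\partial P$ is a capped sphere.*

A *cubical map* $\varphi:K\to[0,1]^N$ is a map sending each face isomorphically onto a face. It is an *immersion* if distinct edges at a vertex have distinct images. Every subcomplex of a cube has an immersion.

There is also an intrinsic criterion. Call two edges parallel if they are joined by a chain of opposite sides of $2$-faces. Each parallel class is a mod $2$ cocycle. So if $H^1(K;\mathbb F_2)=0$, then $K$ immerses in a cube exactly when no two parallel edges share a vertex.

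**Theorem B.** *Let $K$ be connected, and put $b_q=\dim H^q(K;\mathbb F_2)$.*

*(a) If $K$ has a cubical map to a cube and its vertex links are Cohen–Macaulay over $\mathbb F_2$, then*
$$h^c_{k+1}\ge 2^{d-1}\sum_{q=1}^k(-1)^{k-q}b_q\qquad(0\le k\le d-1).$$

*(b) If $K$ immerses in a cube and its vertex links are $\mathbb F_2$-homology spheres, then*
$$g^c_{k+1}\ge 2^{d}\sum_{q=1}^k(-1)^{k-q}b_q\qquad(1\le k+1\le d/2).$$

*In particular, $h^c\geq0$ for $\mathbb F_2$-Cohen–Macaulay complexes with a cubical map to a cube, and $g^c_i\geq0$ for all $1\le i\le d/2$ for spheres that immerse in a cube.*

**Corollary C.** *The cubical generalized lower bound conjecture holds for $d=7$. In every dimension it holds for the class of cubical polytopes whose boundary immerses in a cube.*

Problem 1 is therefore settled completely. Problems 2 and 3 are not settled in general, because parallel classes can cross themselves, even in polytopes [16].

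### The method

Renaudineau and Shaw [15] filter the span of an affine space over $\mathbb F_2$ by powers of the augmentation ideal. Following Quillen, they identify the graded pieces with exterior powers by a surjection and a dimension count. The resulting spectral sequence bounds Betti numbers by Hodge numbers.

The vertex set of a cube is such an affine space. In Section 2 we realize its span inside a fixed exterior algebra and use this to filter a constant sheaf on $K$. The first page computes the $h$- or $g$-numbers of the links, and Adin's inequalities are the Morse inequalities of the spectral sequence.

Sections 3 and 4 remove the immersion hypothesis for $g_2^c$. That argument is elementary and logically independent of Section 2. It is modelled on Gromov's counting version of simplicial rigidity [8], with a level-set argument to handle self-intersections.

## 2. The filtration and the proof of Theorem B

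Fix a cubical map $\varphi=(\varphi_1,\dots,\varphi_N)$. Put $r=n$ in case (a) and $r=n+1$ in case (b). Let
$$\Bbbk=\mathbb F_2(t_{ij}:1\le i\le N,\ 1\le j\le r),\qquad L=\Bbbk^r,\qquad u_i=(t_{i1},\dots,t_{ir})\in L,$$
where the $t_{ij}$ are indeterminates. For an edge $e$, put $u_e=u_i$ if $\varphi(e)$ has direction $i$. The vectors of the edges of a face $\sigma$ span a subspace $L_\sigma$ of dimension $\dim\sigma$.

The exterior algebra $E=\bigwedge L$ is commutative, and $(1+u_i)^2=1$. For each vertex $v$ define the unit
$$w_v=\prod_{i=1}^N(1+u_i)^{\varphi_i(v)}\in E.$$
For an edge $e=vv'$ we have
$$w_vu_e=w_v+w_{v'}.\tag{3}$$
For a fixed vertex $v_0\in\sigma$, the elements $w_v$ with $v\in\sigma$ span $w_{v_0}\bigwedge L_\sigma$. On this span, the augmentation filtration of [15] is the filtration by exterior degree. We now enlarge the span in the remaining directions:
$$\mathcal K_p(\sigma)=\sum_{v\in\sigma}w_v\cdot{\textstyle\bigwedge^{\le p}}L.$$
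Since $w_v$ is a unit,
$$0=\mathcal K_{-1}(\sigma)\subseteq\mathcal K_0(\sigma)\subseteq\dots\subseteq\mathcal K_r(\sigma)=E.$$
Also $\mathcal K_p(\tau)\subseteq\mathcal K_p(\sigma)$ for $\tau\subseteq\sigma$. Hence these spaces filter the cellular cochain complex $C^\bullet(K;E)$. Its $q$-th cohomology has dimension $2^rb_q$.

**Lemma 1.** *The map*
$$\bigoplus_{v\in\sigma}{\textstyle\bigwedge^p}(L/L_\sigma)\longrightarrow\mathcal K_p(\sigma)/\mathcal K_{p-1}(\sigma),\qquad(\alpha_v)\longmapsto\sum_v w_v\alpha_v,$$
*is a well-defined isomorphism, compatible with inclusions of faces.*

*Proof.* Fix $v\in\sigma$. The kernel of $\bigwedge^pL\to\bigwedge^p(L/L_\sigma)$ is spanned by the elements $u_e\beta$, where $e=vv'$ is an edge of $\sigma$ and $\beta\in\bigwedge^{p-1}L$. By (3),
$$w_vu_e\beta=w_v\beta+w_{v'}\beta\in\mathcal K_{p-1}(\sigma).$$
So the map is well defined. It is surjective and compatible with inclusions by construction.

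Summed over $p$, the dimensions of the sources give $2^{\dim\sigma}\cdot2^{r-\dim\sigma}=2^r$. Those of the targets give $\dim E=2^r$. So all the maps are bijective. ∎

For a link $\Delta=\Delta_v$ and a face $F\in\Delta$, let $L_F$ be the span of the $u_e$ with $e\in F$. Define a complex by
$$B^q(\Delta)=\bigoplus_{F\in\Delta,\ |F|=q}{\textstyle\bigwedge}(L/L_F),$$
whose differential is the sum of the quotient maps. Lemma 1 says that the associated graded complex splits over the vertices:
$$\operatorname{gr}C^\bullet(K;E)\cong\bigoplus_{v\in V}B^\bullet(\Delta_v).\tag{4}$$

The complex $B^\bullet$ is, up to duality, the one that defines the Hodge spaces of a fan [7]. Its comparison with a Koszul complex is standard, and we include the proof below.

Let $R=\Bbbk[\Delta]$ be the face ring, with variables $x_e$. Let $\varepsilon_1,\dots,\varepsilon_r$ be the standard basis of $L$, and define linear forms $\theta_j\in R$ by
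$$\eta=\sum_ex_e\otimes u_e=\sum_{j=1}^r\theta_j\otimes\varepsilon_j\in R\otimes E.$$
Put $A=R/(\theta_1,\dots,\theta_n)$. We use two known facts.

- The coefficient matrix of $\theta_1,\dots,\theta_n$ is invertible on every facet of $\Delta$, so these forms are a system of parameters. Since $\Delta$ is Cohen–Macaulay, they are a regular sequence and $\dim A_q=h_q(\Delta)$ [17].
- Let $\Delta$ be a homology $(n-1)$-sphere in characteristic $2$, and let the coefficients of $\theta_1,\dots,\theta_n$ be independent indeterminates. Then multiplication by $(\sum x_e)^{n-2q}$ is an isomorphism $A_q\to A_{n-q}$ for $2q\le n$. This is due to Papadakis and Petrotou [14]; see [11, Theorem 1.2].

In case (b), the edges at $v$ have distinct directions. So all coefficients of $\theta_1,\dots,\theta_{n+1}$ are independent indeterminates. Injectivity is an open condition, so the second fact gives
$$\theta_{n+1}:A_q\to A_{q+1}\ \text{ is injective for }2q<n.\tag{5}$$

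**Lemma 2.** *In case (a), $\dim H^q(B^\bullet(\Delta))=h_q(\Delta)$ for all $q$. In case (b), $\dim H^q(B^\bullet(\Delta))=g_q(\Delta)$ for $2q<n$.*

*Proof.* Grade $R\otimes E$ by degree in $R$, and take multiplication by $\eta$ as differential. Write $x_F=\prod_{e\in F}x_e$ and $u_F=\prod_{e\in F}u_e$. The formula
$$\iota(\alpha)=x_F\otimes u_F\alpha,\qquad\alpha\in{\textstyle\bigwedge}(L/L_F),$$
defines a chain map $B^\bullet(\Delta)\to R\otimes E$, because $u_eu_F=0$ for $e\in F$.

Filter the source by $|F|$ and the target by the size of the support of a monomial. The graded source has zero differential. The graded target is a direct sum over $F\in\Delta$. Choose a complement $L'$ to $L_F$. The summand for $F$ is then the tensor product of $\bigwedge L'$ with the complexes
$$x_e\Bbbk[x_e]\xrightarrow{\ x_e\otimes u_e\ }x_e\Bbbk[x_e]\otimes u_e\qquad(e\in F).$$
Its cohomology is $x_F\otimes u_F\bigwedge L'$. So $\iota$ is a quasi-isomorphism on graded pieces, and hence a quasi-isomorphism.

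Next, take the coefficient of $\varepsilon_1$ and reduce it modulo $\theta_1$. This is a surjective chain map
$$R\otimes E\longrightarrow (R/\theta_1)\otimes{\textstyle\bigwedge}(\varepsilon_2,\dots,\varepsilon_r).$$
Its kernel is the cone of the isomorphism $\theta_1:R\to\theta_1R$, tensored with the remaining exterior algebra. So the kernel is acyclic. Repeat this for $\theta_2,\dots,\theta_n$.

In case (a) we are left with $A$ and the zero differential. In case (b) the cohomology in degree $q$ is
$$\ker(\theta_{n+1}:A_q\to A_{q+1})\ \oplus\ A_q/\theta_{n+1}A_{q-1}.$$
By (5), this has dimension $g_q(\Delta)$ when $2q<n$. ∎

*Proof of Theorem B.* For any finite-dimensional complex $(C^\bullet,\delta)$ in nonnegative degrees,
$$\sum_{q\le k}(-1)^{k-q}\dim H^q(C)=\sum_{q\le k}(-1)^{k-q}\dim C^q-\operatorname{rank}(\delta:C^k\to C^{k+1}).$$
Passing to an associated graded complex preserves each $\dim C^q$ and cannot increase the rank. Therefore (4) gives
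$$\sum_{q=0}^k(-1)^{k-q}\sum_v\dim H^q(B^\bullet(\Delta_v))\ \ge\ 2^r\sum_{q=0}^k(-1)^{k-q}b_q.$$
Now apply Lemma 2, the equality $b_0=1$, and (1) or (2). In case (b), the condition $k+1\le d/2$ is exactly $2k<n$. ∎

Morse inequalities have been combined with Lefschetz properties of links in the simplicial setting by Murai and Novik [13].

## 3. The edge inequality for all pseudomanifolds

Let $K$ be a cubical pseudomanifold of dimension $n\ge2$. For a vertex set $S$ in a graph, let $e(S)$ be the number of edges with both ends in $S$. Let $\bar e(S)$ be the number of edges *meeting* $S$, that is, with at least one end in $S$. Let $N(S)$ be the set of neighbours of $S$ outside $S$.

For $U\subseteq V$ put
$$\Phi(U)=2e(U)-(d+1)|U|+2^d.$$
Then $\Phi(V)=g_2^c$. We identify facets with their vertex sets when convenient. Every facet $C$ satisfies
$$\Phi(C)\ge n2^n-(n+2)2^n+2^{n+1}=0.$$
So the inequality in Theorem A follows from this stronger statement.

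**Proposition 3.** *If $U\subseteq V$ contains a facet, then $\Phi(U)\le\Phi(V)$.*

We begin with surfaces.

**Lemma 4.** *Let $M$ be a connected closed surface glued from squares, with simple graph. Let $S$ be a nonempty vertex set disjoint from some square. Then $\bar e(S)\ge2|S|$. If equality holds and $S$ induces a connected subgraph, then $N(S)$ lies on a $4$-cycle.*

*Proof.* Let $\Omega$ be the union of the open stars of the vertices in $S$. By treating components separately, we may assume that $\Omega$ is connected. Suppose it contains $q$ open squares. It is a noncompact connected surface, so its compactly supported Euler characteristic satisfies
$$\chi=|S|-\bar e(S)+q\le1.$$
Let $\ell$ count, with multiplicity, the sides of these squares that do not meet $S$. Then $4q=2\bar e(S)+\ell$. So $\ell$ is even and
$$\bar e(S)-2|S|=\ell/2-2\chi.$$

The $q$ squares form a nonempty proper subset of the squares of $M$. Their mod $2$ boundary is therefore a nonzero cycle, supported on the $\ell$ sides. Since the graph is simple, $\ell\ge3$, and hence $\ell\ge4$. This proves the inequality.

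If equality holds, then $\chi=1$, $\ell=4$, and the four sides form a $4$-cycle. Suppose $p\in N(S)$ is not on this cycle. Going around $p$, we see that every open edge and square at $p$ lies in $\Omega$. Then $\Omega\cup\{p\}$ is a noncompact connected surface of Euler characteristic $2$, which is impossible. ∎

### Central surfaces

For each facet $C$ and each pair of its directions, take the square through the centre of $C$ in those directions. Each side of this square is the central segment of a ridge $\rho$ in some direction $i$ of $\rho$. Every such pair $(\rho,i)$ occurs exactly twice, once for each facet containing $\rho$.

Glue the squares abstractly along these pairs of sides. The result is a closed surface, whose components we call *central surfaces*. A central surface may pass through the same facet many times.

Let $\Sigma$ be a central surface. Each vertex $p$ of $\Sigma$ lies at the centre of an $(n-2)$-face $\tau_p$. Distinct edges at $p$ lie in distinct ridges containing $\tau_p$.

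Define a graph $Y=Y(\Sigma)$ whose vertices are the pairs $(p,v)$, with $v$ a vertex of $\tau_p$. It has two kinds of edges.

- *Vertical:* join $(p,v)$ to $(p,v')$ when $vv'$ is an edge of $\tau_p$.
- *Horizontal:* for each edge $(\rho,i)$ of $\Sigma$ with ends $p,p'$, and each edge $vv'$ of $\rho$ with $v\in\tau_p$ and $v'\in\tau_{p'}$, join $(p,v)$ to $(p',v')$.

Let $\pi(p,v)=v$. This is a map from $Y$ to the graph of $K$, and it is **injective on the edges at each vertex**. Indeed, the vertical edges at $(p,v)$ go to the edges of $\tau_p$ at $v$. Each horizontal edge goes to the one additional edge at $v$ of a ridge containing $\tau_p$. That edge determines the ridge, because faces are determined by their edges at $v$. In particular, $Y$ is simple.

Each square of $\Sigma$ has $2^{n-2}$ parallel $2$-faces in its facet. Attaching copies of these to the horizontal edges gives a covering surface $\widetilde\Sigma\to\Sigma$ of degree $2^{n-2}$. The covering is unbranched, because going around $p$ leaves $v\in\tau_p$ fixed.

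**Lemma 5.** *Suppose $\Sigma$ has a square in a facet contained in $U$. Put $S'=\pi^{-1}(V\setminus U)$. Then*
$$2\bar e_Y(S')\ge(d+1)|S'|.$$
*If equality holds, then exactly $2|S'|$ horizontal edges meet $S'$, and no vertical edge has exactly one end in $S'$.*

*Proof.* Every component of $\widetilde\Sigma$ contains a lift of the given square, and this lift is disjoint from $S'$. By Lemma 4, at least $2|S'|$ horizontal edges meet $S'$.

The vertical edges form an $(n-2)$-regular graph. So at least $(n-2)|S'|/2$ of them meet $S'$, with equality only if none leaves $S'$. Finally, $4+(n-2)=d+1$. ∎

*Proof of Proposition 3.* Suppose $U\ne V$. By iteration, it suffices to find a nonempty $T\subseteq V\setminus U$ with $\Phi(U\cup T)\ge\Phi(U)$.

There are facets $C\subseteq U$ and $C'\not\subseteq U$ sharing a ridge $\rho$. Let $\Sigma$ be the central surface through $(\rho,i)$, for any direction $i$ of $\rho$. It has squares in both $C$ and $C'$. So Lemma 5 applies, and $S'\neq\emptyset$.

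Put $\mu(v)=|\pi^{-1}(v)|$, and consider the level sets
$$T_j=\{v\in V\setminus U:\mu(v)\ge j\}\qquad(j\ge1).$$
Then $\sum_j|T_j|=|S'|$.

Consider an edge of $K$ with an end outside $U$. By local injectivity, it has at most $\mu(v)$ preimages for each such end $v$. The minimum of these numbers $\mu(v)$ is the number of indices $j$ for which both ends lie in $U\cup T_j$. Summing over edges gives
$$\bar e_Y(S')\le\sum_j\bigl(e(U\cup T_j)-e(U)\bigr).$$
Consequently
$$\sum_{j:\,T_j\ne\emptyset}\bigl(\Phi(U\cup T_j)-\Phi(U)\bigr)\ \ge\ 2\bar e_Y(S')-(d+1)|S'|\ \ge\ 0.$$
The sum has at least one term, so some term is nonnegative. ∎

## 4. The case of equality

The boundary of the $d$-cube has $g_2^c=0$. Capping adds $2^n$ vertices and $(n+2)2^{n-1}$ edges, so it preserves $g_2^c$.

Conversely, suppose that $n\ge3$ and $\Phi(V)=0$. We find a cap and remove it. Write $Q_m$ for the graph of the $m$-cube and $\square$ for the Cartesian product of graphs.

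By Proposition 3, $\Phi(U)\le0$ whenever $U$ contains a facet. Call such a set *tight* if $\Phi(U)=0$. Every facet is tight and induces exactly the graph $Q_n$.

**Step 1. Every nonempty $W\subseteq V$ has $\Phi(W)<2^d$.**

Choose a facet $C$ meeting $W$. Since $e(W)+e(C)\le e(W\cup C)+e(W\cap C)$, we have
$$\Phi(W)\le\Phi(W\cup C)+\Phi(W\cap C)-\Phi(C)\le\Phi(W\cap C).$$
The graph induced on $C$ is $n$-regular, so $\Phi(W\cap C)\le2^d-2|W\cap C|<2^d$.

**Step 2. Every central surface $\Sigma$ is a sphere, and $\pi$ embeds $Y(\Sigma)$ as an induced subgraph.**

Euler's formula gives $f_1(\Sigma)=2f_0(\Sigma)-2\chi(\Sigma)$. Hence
$$2|E(Y)|-(d+1)|V(Y)|=-2^n\chi(\Sigma)\ge-2^d.$$
Put $V_j=\{v\in V:|\pi^{-1}(v)|\ge j\}$. The level-set count bounds the left side from above by
$$\sum_{j:\,V_j\ne\emptyset}\bigl(\Phi(V_j)-2^d\bigr).$$
The first term is at most $-2^d$, since $V_1$ contains a facet. Any further term is negative by Step 1. So $V_2=\emptyset$, and all the inequalities are equalities. This proves the claim.

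Each edge $pp'$ of $\Sigma$ identifies the cubes $\tau_p$ and $\tau_{p'}$, and these identifications are trivial around squares. Since $\Sigma$ is simply connected,
$$Y(\Sigma)\cong G\,\square\,Q_{n-2}.$$
Here $G$ is the graph of $\Sigma$, which is simple, planar and bipartite. The edges of the second factor are the vertical edges.

**Step 3. The complement of a maximal proper tight set is a product.**

A facet is a proper subset of $V$, since otherwise two facets would have the same edges at a vertex. So we can choose a maximal tight set $U\ne V$. Put $T=V\setminus U$. Maximality means:
$$\text{if }\emptyset\ne T'\subseteq T\text{ and }\Phi(U\cup T')\ge0,\text{ then }T'=T.\tag{6}$$
The numbers $\Phi(U\cup T')$, taken over the components $T'$ of the graph induced on $T$, sum to zero. By (6), $T$ is therefore connected.

Choose facets $C\subseteq U$ and $C'\not\subseteq U$ sharing a ridge $\rho$. Since $n\ge3$, the ridge has two distinct directions, which we call $1$ and $2$. Let $Y_i=G_i\square Q_{n-2}$ be the graph associated with the central surface through $(\rho,i)$.

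By Lemma 5 and (6), applied to $T'=T\cap V(Y_i)$, we have $T\subseteq V(Y_i)$. Then
$$0=2\bar e_K(T)-(d+1)|T|\ \ge\ 2\bar e_{Y_i}(T)-(d+1)|T|\ \ge\ 0.$$
So every edge meeting $T$ lies in $Y_i$, and equality holds in Lemma 5. It follows that $T=S_i\times Q_{n-2}$, where $S_i$ is connected in $G_i$ and meets exactly $2|S_i|$ edges. By Lemma 4, the nonempty set $N(S_i)$ lies on a $4$-cycle.

Let $Z$ be the graph induced on $T\cup N(T)$. Let $D_i$ be the connected subgraph of $G_i$ induced on $S_i\cup N(S_i)$. We have two decompositions
$$Z=D_1\square Q_{n-2}=D_2\square Q_{n-2}.$$

In either decomposition, the edges along one coordinate of $Q_{n-2}$ form a full equivalence class for the relation generated by "opposite sides of a $4$-cycle". Indeed, these edges form both a matching and a cut, so they are closed under the relation. They are all related because $D_i$ is connected.

Take an edge of $C'$ in direction $1$ that meets $T$. It is horizontal in $Y_1$ and vertical in $Y_2$. So its class is a coordinate class of the second decomposition, and it consists entirely of horizontal edges of the first. Flipping this coordinate preserves $T$ and each layer $D_1\times\{y\}$. Therefore
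$$D_1=\Gamma\square Q_1,\qquad S_1=S\times Q_1,\qquad Z=\Gamma\square Q_{n-1},\qquad T=S\times Q_{n-1}$$
for a connected bipartite graph $\Gamma$ and a nonempty set $S\subseteq V(\Gamma)$.

**Step 4. $Z$ is the graph of a $d$-cube, and $T$ is one of its facets.**

Contract one copy of $\Gamma$ in the planar graph $\Gamma\square Q_1$. The resulting vertex is adjacent to every vertex of the other copy, so $\Gamma$ is outerplanar.

Let $\Gamma$ have $x$ vertices and $m$ edges. In an outerplane drawing, the $m-x+1$ bounded faces have length at least $4$, and the outer face has length at least $x$. Thus $2m\ge4(m-x+1)+x$, that is,
$$m\le(3x-4)/2.\tag{7}$$
If equality holds and $x\ge3$, then the outer boundary is a Hamilton cycle and all bounded faces are quadrilaterals. In that case every edge lies on a $4$-cycle.

From $\bar e(S_1)=2|S_1|$ we get $2\bar e_\Gamma(S)+|S|=4|S|$, so $\bar e_\Gamma(S)=3|S|/2$. Since $N(S_1)$ lies on a $4$-cycle, $V(\Gamma)\setminus S$ is either a single vertex or two adjacent vertices.

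A single vertex would give $m=3(x-1)/2$, contradicting (7). So $V(\Gamma)\setminus S$ is an edge $aa'$, and $m=3(x-2)/2+1$. This is equality in (7). Hence there is a $4$-cycle $a\,b\,b'a'$ with $b,b'\in S$.

Adding $T'=\{b,b'\}\times Q_{n-1}$ to $U$ adds $2^n$ vertices and at least $n2^{n-1}+2^n$ edges. So $\Phi(U\cup T')\ge0$, and (6) gives $T'=T$. Thus $\Gamma$ is a $4$-cycle and $Z=Q_d$. The sets $T$ and $F_0=N(T)$ are opposite facets of this cube.

**Step 5. Removing the cap.**

Every $v\in T$ has degree $n+1$. Its link is pure of dimension $n-1$, with each codimension-one face in two facets. So the link is the boundary of a simplex.

A $4$-cycle of $K$ with two adjacent vertices in $T$ lies in $Z$. If three of its vertices are in $T$, then so is the fourth. A facet of $K$ containing $v\in T$ has at least $n-1$ of its edges at $v$ inside $T$. By induction on the distance from $v$, the ridge spanned by $n-1$ such edges lies in $T$. The whole facet therefore lies in $Z$. Its graph is a copy of $Q_n$ in $Q_d$, hence a facet of the cube $Z$.

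It follows that the facets of $K$ meeting $T$ are exactly the $2d-1$ facets of $Z$ other than $F_0$. Faces are determined by their graphs, so these facets form a subcomplex isomorphic to the boundary of the $d$-cube with the interior of $F_0$ removed.

Suppose first that some facet $F$ of $K$ has the same edges as $F_0$ at a vertex $w$. Then $F$ contains the ridges of $K$ that lie in $F_0$ and pass through $w$. As $n\ge3$, these ridges contain all edges of $F_0$ at the neighbours of $w$ in $F_0$. By connectivity, $F$ and $F_0$ have the same graph. So $K$ contains the boundary of a $d$-cube, and equals it because $K$ is a pseudomanifold.

Otherwise, delete all faces meeting $T$ and fill in $F_0$ as a facet. In the resulting complex $K'$, faces are still determined by their edges at a vertex. So $K'$ is a cubical pseudomanifold. It has vertex set $U$ and $g_2^c(K')=\Phi(U)=0$. By induction on $f_0$, it is a capped sphere, and hence so is $K$.

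This completes the proof of Theorem A. ∎

## 5. The corollaries

*Proof of Corollary A′.* We use the standard reduction to edges, which was noted in [9]. The vertex figures of $P$ are simplicial polytopes of dimension $d-1\ge3$. By Barnette's lower bound theorem [5], for $1\le j\le d-1$,
$$f_{j-1}(\Delta_v)\ge\alpha_j\deg v-\beta_j.$$
Here $\alpha_j>0$ and $\beta_j$ depend only on $d$ and $j$, and equality holds for stacked spheres. Summing over $v$ and applying Theorem A gives
$$2^jf_j\ \ge\ 2\alpha_jf_1-\beta_jf_0\ \ge\ \alpha_j\bigl((d+1)f_0-2^d\bigr)-\beta_jf_0.$$

Capped spheres have stacked links, so both inequalities are equalities for them. A sphere with $t$ caps has $(t+2)2^{d-1}$ vertices and the face numbers displayed in the corollary. The bound just proved and the stated bound are thus affine functions of $f_0$ that agree for $t=0,1,2,\dots$, so they coincide.

Equality for one $j$ forces $g_2^c=0$, and then Theorem A shows that $\partial P$ is capped. ∎

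*Proof of Corollary C.* For $d=7$, we have $g_1^c\ge0$ by [6], $g_2^c\ge0$ by Theorem A, and $g_3^c\ge0$ by [12]. The cone contains the orthant by [2, Theorem 1].

For polytopes whose boundary immerses in a cube, Theorem B(b) places the cone inside the orthant. The polytopes used in [2] to approach the coordinate rays are capped polytopes and Sanyal–Ziegler projections of deformed cubes. Their boundaries are subcomplexes of cubes, so the reverse inclusion holds within this class. ∎
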